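\documentclass[reqno]{amsart}
\usepackage[scale=0.75, centering, headheight=14pt]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[citecolor=blue,colorlinks]{hyperref}

\renewcommand\labelenumi{(\roman{enumi})}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Laminates and hyperbolic systems with one entropy}
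\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the differential inclusion that Kirchheim, M\"uller and \v Sver\'ak associated to the $p$-system with its physical entropy. In the genuinely nonlinear case it is known to contain no $T_4$, no $T_5$, and in fact no $T_N$ configuration. We prove that compactness fails nevertheless. For every strictly convex and increasing stress function, and near every state, the rank-one convex hull is non-trivial and there are exact solutions that converge weakly but not strongly. As a consequence, every Riemann problem whose classical solution contains a shock has infinitely many bounded entropy solutions, both for the genuinely nonlinear $p$-system and for the full one-dimensional Euler system of an ideal gas. For approximate solutions, the loss of compactness extends to all strictly hyperbolic systems of at least two equations with one uniformly convex entropy.
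\end{abstract}

\maketitle

\section{Introduction}

This paper concerns bounded weak solutions of the $p$-system
\begin{equation}\label{psystem}
\partial_tu-\partial_x(a(v))=0,\qquad \partial_tv-\partial_xu=0,
\end{equation}
subject to the single entropy condition
\begin{equation}\label{entropy}
\partial_t\left(\tfrac12u^2+F(v)\right)-\partial_x(ua(v))\le0.
\end{equation}
The stress $a$ is an increasing function on an open interval $I_0\subset\R$, and $F$ is a primitive of $a$. When \eqref{entropy} is an equality, the three conservation laws have local potentials, which form a Lipschitz map $\psi$ with values in $\R^3$ such that, almost everywhere,
\begin{equation}\label{inclusion}
D\psi=(\partial_t\psi,\partial_x\psi)\in K_a:=\{X_a(u,v):u\in\R,\ v\in I_0\},\qquad
X_a(u,v):=\begin{bmatrix}a(v)&u\\u&v\\ua(v)&\frac12u^2+F(v)\end{bmatrix}.
\end{equation}
One says that \emph{compactness} holds for a set of matrices $K$ if every equi-Lipschitz, weakly-$*$ convergent sequence $\psi_k$ with $\dist(D\psi_k,K)\to0$ in $L^1_{\rm loc}$ converges strongly in $W^{1,1}_{\rm loc}$. In the genuinely nonlinear case $a'>0$, $a''\ne0$, R. J. DiPerna \cite{DIP} proved a local compactness theorem that uses \eqref{entropy} together with a second entropy. Larger systems usually have only one entropy. For this reason B. Kirchheim, S. M\"uller and V. \v Sver\'ak asked in \cite[Section 7]{KMS} what can be obtained from \eqref{entropy} alone, and in particular whether the rank-one convex hull of $K_a$ is locally trivial.

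A. Lorent and G. Peng showed in \cite{LP2} that the identities satisfied by the minors do not suffice to prove compactness. Later work looked for the standard obstructions to compactness, namely rank-one connections and $T_N$ configurations (the definition is recalled in Section \ref{SecTN}). For strictly convex and increasing $a$, rank-one connections and $T_4$ configurations were excluded in \cite{LP1}, and $T_5$ configurations by C. J. P. Johansson and R. Tione in \cite{JT}. The $T_4$ result was extended to a large class of systems by S. G. Krupa and L. Sz\'ekelyhidi \cite{KS}, and a class of $T_N$ configurations was excluded by G. Peng and A. Vuolo \cite{PV}. Finally, Krupa \cite{KR} proved that in the genuinely nonlinear case there are no $T_N$ configurations for any $N$, and no $T_\infty$ configurations. In $\R^{2\times2}$ the absence of rank-one connections and $T_4$ configurations already forces the rank-one convex hull of a compact set to be trivial \cite{SZ}. For $K_a$, both the question on the hull and that of compactness have, as far as we know, remained open.

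Uniqueness is in a similar state. R. M. Chen, A. Vasseur and C. Yu \cite{CVY} constructed non-unique continuous solutions of certain one-dimensional systems, without a convex entropy inequality. The closest result to ours is again in \cite{KR}. There, a computer-assisted search produces a particular function $a$, which is not genuinely nonlinear, for which $K_a$ contains a $T_6$ configuration and some Riemann problem has infinitely many solutions satisfying \eqref{entropy}.

Our first theorem shows that compactness fails for every function $a$ considered in \cite{LP1,JT}. It fails locally, and it fails for exact solutions.

\begin{theorem}\label{teo1}
Let $a$ be increasing and either strictly convex or strictly concave, and let $O\subset\R\times I_0$ be open and non-empty. There exist a compact set $K\subset X_a(O)$ and a matrix $P\notin K_a$ with the following properties.
\begin{enumerate}
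\item $P$ is the barycenter of a laminate supported in $K$. In particular, $P$ belongs to the rank-one convex hull of $K$.
\item For every open set $\Omega\subset\R^2$ and every $\varepsilon>0$ there is a Lipschitz map $\psi:\R^2\to\R^3$ with
\[
D\psi\in K\ \text{ a.e. in }\Omega,\qquad \psi(z)=Pz\ \text{ for }z\notin\Omega,\qquad \sup_z|\psi(z)-Pz|\le\varepsilon.
\]
\end{enumerate}
\end{theorem}

Letting $\varepsilon\to0$ in (ii) gives solutions of \eqref{inclusion} whose gradients converge weakly-$*$ to $P$ and stay at a positive distance from it.

We next consider Riemann data, equal to a constant state $U_L$ for $x<0$ and to a constant state $U_R$ for $x>0$. By the \emph{classical solution} we mean Lax's self-similar solution, with no vacuum; see \cite[Chapters 17--18]{SM}. All the solutions that we construct are bounded and coincide with the datum for $|x|>Ct$, so they attain it strongly.

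\begin{theorem}\label{teo2}
Let $a\in C^2(I_0)$ satisfy $a'>0$ and $a''\ne0$ on $I_0$. If a Riemann problem for \eqref{psystem} has a classical solution that contains a shock, then it has infinitely many bounded weak solutions on $(0,\infty)\times\R$ satisfying \eqref{entropy}. Their values can be confined to any neighborhood of the range of the classical solution.
\end{theorem}

This covers all the pressure laws $-a(v)=v^{-\gamma}$, $\gamma\ge1$, and arbitrarily weak shocks. Thus a regularity assumption such as the strong trace property of \cite{CKV} is needed for uniqueness even in the genuinely nonlinear case and for small oscillations.

System \eqref{psystem} has many entropies besides \eqref{entropy}, and we do not claim that our solutions respect them. However, a solution of \eqref{inclusion} conserves energy, and so it is a solution with constant specific entropy of the full Euler system. For an ideal gas with exponent $\gamma>1$, this system reads in Lagrangian coordinates
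\begin{equation}\label{euler}
\partial_tu+\partial_xp=0,\qquad\partial_tv-\partial_xu=0,\qquad\partial_t\Big(\frac{u^2}2+\frac{pv}{\gamma-1}\Big)+\partial_x(pu)=0.
\end{equation}
Here we can impose the whole family of physical entropy inequalities:
\begin{equation}\label{eulerentropy}
\partial_t\,\chi(pv^\gamma)\ge0\quad\text{for every continuous non-decreasing function }\chi.
\end{equation}

\begin{theorem}\label{teo3}
If a Riemann problem for \eqref{euler} has a classical solution that contains a shock, then it has infinitely many bounded weak solutions on $(0,\infty)\times\R$ that satisfy \eqref{eulerentropy} and have $v$ and $p$ bounded below by a positive constant.
\end{theorem}

In both theorems the presence of a shock is necessary, see Remark \ref{sharp}. Our last theorem says that the non-triviality of the hull is a general feature of systems $\partial_tU-\partial_x(f(U))=0$ with one entropy.

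\begin{theorem}\label{teo4}
Let $O\subset\R^n$ be open, and let $f\in C^2(O,\R^n)$ and $\eta,q\in C^2(O)$ satisfy $Dq=D\eta\,Df$. Assume that at some $U_0\in O$ the matrix $D^2\eta(U_0)$ is positive definite and $Df(U_0)$ has at least two simple eigenvalues. Then the set of matrices
\[
X(U):=\begin{bmatrix}f(U)&U\\q(U)&\eta(U)\end{bmatrix}\in\R^{(n+1)\times2},\qquad U\in O,
\]
supports a laminate that is not a Dirac mass. In particular, compactness fails for this set.
\end{theorem}

Our laminates come from infinite trees of splittings with geometrically decreasing amplitudes. No cycle ever closes, which is why they are not detected by $T_N$ configurations. The mechanism is the following. A jump of size $r$ produces an amount $o(r^2)$ of entropy. Finer oscillations of size $r/2$ on its two sides carry an entropy flux of order $r^2$, and this flux can be tuned by distributing the oscillations between the two characteristic families. The finer oscillations can therefore cancel the production of the jump exactly, and their own production is cancelled by the next generation.

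In Section \ref{SecPrel} we prove the convex integration statement that we need. Section \ref{SecStates} contains the main construction. Theorems \ref{teo1}, \ref{teo2} and \ref{teo3} are deduced from it in Section \ref{SecProofs}, and Theorem \ref{teo4} is proved independently in Section \ref{SecGeneral}. In Section \ref{SecTN} we check that Krupa's theorem on $T_N$ configurations holds under the hypotheses of Theorem \ref{teo1}.

\subsection{Notation}
Points of $\R^2$ are denoted by $z=(t,x)$, and $|\cdot|$ applied to a set is its Lebesgue measure. Closed and open segments of matrices are written $[A,B]$ and $(A,B)$; they are \emph{rank-one segments} if $\rank(A-B)=1$. We use the subspaces
\[
L:=\{X\in\R^{3\times2}:X_{12}=X_{21}\}\supset K_a,\qquad L':=\{X\in L:X_{22}=X_{31}\}.
\]
For $X\in L$ we write
\begin{equation}\label{coordinates}
X=\begin{bmatrix}\sigma&u\\u&v\\Q&E\end{bmatrix},\qquad e:=E-\tfrac12u^2,\quad G:=e+\tfrac12\sigma v,\quad j:=Q-u\sigma,\quad\xi:=(v,\sigma,G).
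\end{equation}
Then $(\xi,u,j)\in\R^5$ are global coordinates on $L$, polynomial with polynomial inverse, and $e$ is a function of $\xi$. We write $u(X)$, $\xi(X)$, and so on when the matrix has to be specified. In these coordinates
\begin{equation}\label{Kcoord}
K_a=\{X\in L:\xi\in\Gamma(I_0),\ j=0\},\qquad\text{where }\ \Gamma(v):=\big(v,\ a(v),\ F(v)+\tfrac12va(v)\big).
\end{equation}

\section{Preliminaries on laminates and convex integration}\label{SecPrel}

A \emph{laminate} is a compactly supported probability measure on a space of matrices that satisfies Jensen's inequality for all rank-one convex functions. Examples are the \emph{laminates of finite order}. These are obtained from a Dirac mass by finitely many splittings, each of which replaces an atom by two rank-one connected atoms with the same total mass and barycenter. Weak-$*$ limits of laminates with uniformly bounded supports are laminates. Every laminate is a homogeneous gradient Young measure, so compactness fails for any set that supports a laminate other than a Dirac mass; see \cite[Section 4]{MU}.

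\begin{definition}
Let $P\in\R^{3\times2}$ and $\cE\subset\R^{3\times2}$. We write $P\leadsto\cE$ if for every bounded open set $\Omega\subset\R^2$ there is a Lipschitz map $\psi:\R^2\to\R^3$ such that $\psi(z)=Pz$ outside $\Omega$, and $\psi$ is locally affine with gradient in $\cE$ on an open subset of $\Omega$ of full measure.
\end{definition}

We will often glue maps in the following way. If the $\Omega_k$ are countably many disjoint open sets and the $\phi_k$ are equi-Lipschitz maps on $\R^2$ with $\phi_k=0$ outside $\Omega_k$, then $\sum_k\phi_k$ is Lipschitz with the same constant. In particular, if $\cV$ and $\cE$ are bounded, $P\leadsto\cV$, and $Y\leadsto\cE$ for all $Y\in\cV$, then $P\leadsto\cE$.

The next proposition is a variant of the exhaustion arguments of convex integration, for which we refer to \cite{KIRK,MS}. We need a target set $\cE$ that is not necessarily open, and we need to work either in $L$ or in one of the quadrics
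\[
N_\alpha:=\{X\in L:G=\alpha_0+\alpha_1v+\alpha_2\sigma\},\qquad\alpha\in\R^3.
\]

\begin{proposition}\label{exhaustion}
Let $N$ be one of the sets $L$, $L'$, $N_\alpha$, and let $\cV\subset N$ be bounded and relatively open. If $N=N_\alpha$, assume also that $v-2\alpha_2$ has constant sign and is bounded away from zero on $\cV$. Suppose that every point of $\cV$ lies on a rank-one segment $(A,B)\subset\cV$ with $A,B\in\cE$. Then $P\leadsto\cE$ for every $P\in\cV$.
\end{proposition}

The building block is a perturbation that reaches the end of a segment exactly on a fixed portion of its domain, and stays away from it elsewhere.

\begin{lemma}\label{block}
There is $\theta\in(0,1)$ with the following property. Let $N\in\{L,L'\}$, let $C\in N$ have rank one, and let $\varepsilon>0$. Then there are an open rectangle $R$, an open rhombus $R'\subset R$ with $|R'|=\theta|R|$, and a Lipschitz map $\phi:\R^2\to\R^3$ with compact support in $R$, such that $D\phi=C$ in $R'$. Off the four lines that contain the sides of $R'$, the map $\phi$ is smooth, $D\phi\in N$, and
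\[
\dist\big(D\phi,[-\tfrac12C,\tfrac12C]\big)<\varepsilon\quad\text{outside }R'.
\]
\end{lemma}

\begin{proof}
Let $k(s):=\frac16\sgn(s)\max\{|s|-1,0\}^3$, so that $k\in C^{2,1}$ and $k'''$ is the indicator function of $\{|s|>1\}$. Set
\[
f_0(\tau,s):=\tfrac16s^3-\tfrac12k(s+\tau)-\tfrac12k(s-\tau).
\]
On $\Delta:=\{|\tau|+|s|<1\}$ we have $f_0=s^3/6$. Outside $\Delta$, and off the lines $|s\pm\tau|=1$, the derivative $\partial_s^3f_0$ equals $0$ or $\frac12$. For $|\tau|\le2$ and $\pm s>3$, the function $f_0$ is a quadratic polynomial in $s$ with bounded coefficients. Take $\zeta\in C_c^\infty((-2,2),[0,1])$ with $\zeta=1$ on $[-1,1]$, and for $\Lambda>3$ let
\[
f(\tau,s):=\zeta(\tau)\zeta(s/\Lambda)f_0(\tau,s).
\]
Then $\partial_s^3f=\zeta(\tau)\partial_s^3f_0$ for $|s|<\Lambda$ and $\partial^3_sf=O(1/\Lambda)$ for $|s|\ge\Lambda$. We fix $\Lambda$ so large that $|\partial_s^3f|\le\frac12$ outside $\Delta$, and we put $\theta:=1/(8\Lambda)$.

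Write $C=b\otimes n$ with $|n|=1$. For $\kappa>0$ let $R$ and $R'$ be the preimages of $(-2,2)\times(-2\Lambda,2\Lambda)$ and of $\Delta$ under $z\mapsto(\kappa\,n^\perp\cdot z,\ n\cdot z)$, and let $g(z):=f(\kappa\,n^\perp\cdot z,\ n\cdot z)$. Then
\[
D^3g=(\partial_s^3f)\,n\otimes n\otimes n+O(\kappa),
\]
and the error term vanishes in $R'$. If $N=L$, then $b=(\beta n_1,\beta n_2,\beta')$ for some $\beta,\beta'\in\R$, and with $\partial_n:=n\cdot\nabla$ we set
\[
\phi:=(\beta\,\partial_t\partial_ng,\ \beta\,\partial_x\partial_ng,\ \beta'\partial_n\partial_ng).
\]
If $N=L'$, then $b=\beta(n_1^2,n_1n_2,n_2^2)$ and we set $\phi:=\beta(\partial_{tt}g,\partial_{tx}g,\partial_{xx}g)$. In both cases $D\phi\in N$ and $D\phi=(\partial_s^3f)C+O(\kappa)$, with $D\phi=C$ in $R'$. It remains to take $\kappa$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exhaustion}]
We may assume $\cE\subset\overline\cV$. Fix $P\in\cV$ and a bounded open set $\Omega$.

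\smallskip
\emph{Case 1: $N=L$ or $N=L'$.} Suppose that a Lipschitz map $\psi_k$ is smooth on an open set $\Omega_k\subset\Omega$, with $D\psi_k\in\cV$ there. We start from $\psi_0(z)=Pz$ and $\Omega_0=\Omega$.

Let $z_0\in\Omega_k$ and let $\ell$ be the first order Taylor polynomial of $\psi_k$ at $z_0$. By the Poincar\'e lemma, near $z_0$ there are smooth potentials such that
\begin{align*}
\psi_k-\ell&=(\partial_tg,\partial_xg,g_1),& g&=O(|z-z_0|^3),\quad g_1=O(|z-z_0|^2),&&\text{if }N=L,\\
\psi_k-\ell&=(\partial_{tt}g,\partial_{tx}g,\partial_{xx}g),& g&=O(|z-z_0|^4),&&\text{if }N=L'.
\end{align*}
Multiply the potentials by $1-\omega((z-z_0)/r)$, where $\omega\in C_c^\infty(B_1)$ equals $1$ on $B_{1/2}$. This changes $\psi_k$ only in $B_r(z_0)$, keeps the gradient in $N$, and changes the gradient by $O(r)$. For all small $r$ the new gradient thus lies in $\cV$, and it equals $Y:=D\psi_k(z_0)$ in $B_{r/2}(z_0)$.

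By hypothesis $Y\in(A,B)\subset\cV$ with $A,B\in\cE$, and we may assume $|A-Y|\le|B-Y|$. With $C:=A-Y$, the compact segment $Y+[-\frac12C,\frac12C]$ is contained in $\cV$. So is its $\varepsilon$-neighborhood in $N$ for some $\varepsilon>0$. Let $R$ and $\phi$ be given by Lemma \ref{block}. Cover at least half of $B_{r/2}(z_0)$ by finitely many disjoint copies $z_i+r_iR$ contained in it, and add the maps $r_i\phi((z-z_i)/r_i)$. The gradient now equals $A$ on finitely many rhombi of total measure at least $\frac\theta8|B_r|$. In the rest of $B_r(z_0)$, off finitely many segments, the map is smooth with gradient in $\cV$.

By Vitali's theorem we can do this in finitely many disjoint balls that are contained in $\Omega_k$ and cover at least half of it. Call the result $\psi_{k+1}$, and let $\Omega_{k+1}$ be $\Omega_k$ minus the closed rhombi and the closed segments. Then $|\Omega_{k+1}|\le(1-\frac\theta{16})|\Omega_k|$ and $\psi_{k+1}=\psi_k$ outside $\Omega_k$. The maps $\psi_k$ have gradients in $\overline\cV$, and at almost every point the sequence is eventually constant. Hence they converge uniformly to a Lipschitz map, which is affine with gradient in $\cE$ on each rhombus. The rhombi fill $\Omega$ up to a null set, so $P\leadsto\cE$.

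\smallskip
\emph{Case 2: $N=N_\alpha$.} The invertible substitution
\[
\psi\mapsto(\psi_1,\ \psi_2-2\alpha_2x,\ \psi_3-\alpha_0x-\alpha_1\psi_2),
\]
where the indices now denote components, acts affinely on gradients and preserves $L$ and the rank of differences. It replaces $v$ by $v-2\alpha_2$ and $G$ by $G-\alpha_0-\alpha_1v-\alpha_2\sigma$. We may therefore assume $\alpha=0$, that is, $N=\{X\in L:2E=u^2-\sigma v\}$.

We pass to Eulerian coordinates, as in \cite{WA}. The linear automorphism
\[
T(t,x,p_1,p_2,p_3):=(t,p_2,2p_3,-p_1,x)
\]
of $\R^2\times\R^3$ maps the graph of a matrix $X\in L$ with $v\ne0$ onto the graph of
\[
\Theta(X):=\frac1v\begin{bmatrix}2(Qv-uE)&2E\\u^2-\sigma v&-u\\-u&1\end{bmatrix}.
\]
The map $\Theta$ is a homeomorphism from $N\cap\{v\ne0\}$ onto $\{Y\in L':Y_{32}\ne0\}$, since from $Y$ one recovers $v,u,E,\sigma,Q$ in this order. Two matrices differ by rank one exactly when their graphs meet in a line, so $\Theta$ preserves rank-one connections. The entries of $v\,\Theta(X)$ are affine functions of the entries and the $2\times2$ minors of $X$, hence they are affine along rank-one segments. If $(A,B)\subset\cV$ is such a segment and $X=\lambda A+(1-\lambda)B$, it follows that
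\[
\Theta(X)=\frac{\lambda v(A)}{v(X)}\,\Theta(A)+\frac{(1-\lambda)v(B)}{v(X)}\,\Theta(B).
\]
Since $v(A)$ and $v(B)$ have the same sign, $\Theta$ maps $(A,B)$ onto $(\Theta(A),\Theta(B))$. Thus Case 1 applies in $L'$ and gives $\Theta(P)\leadsto\Theta(\cE)$.

Let $\Psi(t,y)$ be a corresponding map for the domain $\Omega':=\{(t,u(P)t+v(P)x):(t,x)\in\Omega\}$. The derivative $\partial_y\Psi_3$ has constant sign and is bounded away from zero. Hence $S(t,y):=(t,\Psi_3(t,y))$ is a bi-Lipschitz homeomorphism of $\R^2$. Outside $\Omega'$ it is the inverse of the linear map that defines $\Omega'$, so $S(\Omega')=\Omega$. The Lipschitz map $\psi:=(-\Psi_2,\,y,\,\frac12\Psi_1)\circ S^{-1}$ has graph $T^{-1}(\operatorname{graph}\Psi)$. It therefore equals $Pz$ outside $\Omega$, and it is locally affine with gradient in $\cE$ on an open subset of $\Omega$ of full measure.
\end{proof}

\section{Averaged states near $K_a$}\label{SecStates}

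In this section $a$ is as in Theorem \ref{teo1}. To each short interval $J$ we attach a set of matrices $\cU_J$, which is close to $K_a$ when $J$ is small. We then show that each element of $\cU_J$ splits into elements attached to the two halves of $J$.

\subsection{Rank-one segments in $L$}
Given $X_-,X_+\in L$, we denote their coordinates by $\xi_\pm,u_\pm,j_\pm$ and write $[u]:=u_+-u_-$, and likewise for the other quantities in \eqref{coordinates}. We will use the Hugoniot function
\[
h=h(\xi_-,\xi_+):=[e]-\tfrac12(\sigma_++\sigma_-)[v].
\]

\begin{lemma}\label{segments}
Let $[v]\ne0$. Then $\rank(X_+-X_-)=1$ if and only if there is $c\in\R$ such that
\begin{equation}\label{jump}
[\sigma]=c^2[v],\qquad[u]=c[v],\qquad[j]=ch.
\end{equation}
In this case the matrix $\lambda X_++(1-\lambda)X_-$ has coordinates
\begin{equation}\label{mean}
\begin{gathered}
\xi=\lambda\xi_++(1-\lambda)\xi_-,\qquad u=\lambda u_++(1-\lambda)u_-,\\
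j=\lambda j_++(1-\lambda)j_-+\lambda(1-\lambda)c^3[v]^2.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
The second column of $X_+-X_-$ is not zero, so the rank is one exactly when the first column is $c$ times the second for some $c$. For the first two rows this amounts to the first two equations in \eqref{jump}. Moreover,
\[
[Q]=[j]+\tfrac12(u_++u_-)[\sigma]+\tfrac12(\sigma_++\sigma_-)[u],\qquad[E]=[e]+\tfrac12(u_++u_-)[u].
\]
Hence the first two equations in \eqref{jump} imply
\begin{equation}\label{production}
c[E]-[Q]=ch-[j],
\end{equation}
which proves the first claim. The function $G=E+\frac12(\sigma v-u^2)$ is an entry plus a multiple of a minor, so $\xi$ is affine along rank-one segments. Finally, $Q$ is affine and
\[
\lambda u_+\sigma_++(1-\lambda)u_-\sigma_--u\sigma=\lambda(1-\lambda)[u][\sigma]=\lambda(1-\lambda)c^3[v]^2,
\]
which gives the formula for $j$.
\end{proof}

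\subsection{The splitting step}
Let $\delta\in(0,1)$ be an absolute constant, to be fixed in Lemma \ref{splitting}. For the rest of the section, $I\subset I_0$ is a compact interval of positive length such that, for some $m>0$,
\begin{equation}\label{pinching}
m\le\frac{a(v)-a(v')}{v-v'}\le(1+\delta)m\qquad\text{for all distinct }v,v'\in I.
\end{equation}
Let $J\subset I$ be a compact interval of positive length, with closed left and right halves $J_-$ and $J_+$. We call $\rho\in C(J)$ an \emph{admissible density} if $\int_J\rho=1$ and $\max\rho<(1+\delta)\min\rho$. With $\Gamma$ as in \eqref{Kcoord}, we define
\[
M_J:=\Big\{\int_J\Gamma\rho\,dv:\rho\text{ admissible}\Big\},\qquad
\cU_J:=\Big\{X\in L:\xi\in M_J,\ |j|<\tfrac1{20}m^{3/2}|J|^2\Big\}.
\]
For $P\in\cU_J$ we introduce the following bounded sets:
\begin{itemize}
\item $\cE_\pm(P,J):=\{X\in\cU_{J_\pm}:|u(X)-u(P)|<\sqrt m\,|J|\}$, and their union $\cE(P,J)$;
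\item $\cV(P,J)$, the union of all rank-one segments $(X_-,X_+)$ with $X_\pm\in\cE_\pm(P,J)$;
\item $\cW(P,J)$, the union of all segments $(Y,Y')$ whose endpoints lie in $\cV(P,J)$ and have the same $\xi$ and $u$ but different $j$.
\end{itemize}
The segments in the last item are rank-one segments, because only the entry $Q$ varies along them. The next lemma is the key step of the paper.

\begin{lemma}\label{splitting}
If the absolute constant $\delta$ is small enough, then $P\in\cW(P,J)$ for every $P\in\cU_J$.
\end{lemma}

\begin{proof}
Write $\xi(P)=\int_J\Gamma\rho$ with $\rho$ admissible, and let $\lambda:=\int_{J_+}\rho$. The restrictions of $\rho$ to $J_\pm$, normalized to have integral one, are admissible densities $\rho_\pm$. With $\xi_\pm:=\int_{J_\pm}\Gamma\rho_\pm\in M_{J_\pm}$ we have $\xi(P)=\lambda\xi_++(1-\lambda)\xi_-$. Both $[v]$ and $[\sigma]$ are positive. Let $c$ be either of the two roots of $c^2=[\sigma]/[v]$, and let $\ell:=|J|/2$. We claim that
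\begin{equation}\label{estimates}
\lambda=\tfrac12+O(\delta),\qquad[v]=\ell\,(1+O(\delta)),\qquad|c|=\sqrt m\,(1+O(\delta)),\qquad h=m\ell^2\,O(\delta),
\end{equation}
with absolute implicit constants. To see this, note that
\[
e_\pm=\int_{J_\pm}\Big(F(v)+\tfrac12(v-v_\pm)(a(v)-\sigma_\pm)\Big)\rho_\pm(v)\,dv.
\]
It follows that $\lambda$, $[v]$, $c$ and $h$ do not change if we translate the variable $v$, or if we add an affine function to $F$ and its slope to $a$. So we may assume $J=[-\ell,\ell]$ and $a(0)=F(0)=0$. Replacing $a,F,\rho$ by $a(\ell\,\cdot)/(m\ell)$, $F(\ell\,\cdot)/(m\ell^2)$, $\ell\rho(\ell\,\cdot)$ divides $[v]$, $c$, $h$ by $\ell$, $\sqrt m$, $m\ell^2$ respectively. So we may also assume $\ell=m=1$. Then, uniformly,
\[
a(v)=v+O(\delta),\qquad F(v)=\tfrac12v^2+O(\delta),\qquad\rho=\tfrac12+O(\delta),\qquad\rho_\pm=1+O(\delta).
\]
Hence $\lambda=\frac12+O(\delta)$ and $\xi_\pm=(\pm\frac12,\pm\frac12,\frac13)+O(\delta)$. In particular $[e]$ and $\sigma_++\sigma_-$ are $O(\delta)$, and \eqref{estimates} follows.

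Return to the original variables, and let $X_\pm$ be the matrices with coordinates $\xi_\pm$ and
\[
u_+:=u(P)+(1-\lambda)c[v],\quad u_-:=u(P)-\lambda c[v],\qquad j_+:=(1-\lambda)ch,\quad j_-:=-\lambda ch.
\]
For small $\delta$, \eqref{estimates} gives $|u_\pm-u(P)|<2\sqrt m\,\ell$ and $|j_\pm|<\frac1{20}m^{3/2}\ell^2$. Thus $X_\pm\in\cE_\pm(P,J)$. By Lemma \ref{segments}, the matrix $Y_c:=\lambda X_++(1-\lambda)X_-$ belongs to $\cV(P,J)$, has the same $\xi$ and $u$ as $P$, and satisfies
\[
j(Y_c)=\lambda(1-\lambda)c^3[v]^2=\sgn(c)\,\tfrac1{16}m^{3/2}|J|^2(1+O(\delta)).
\]
Since $|j(P)|<\frac1{20}m^{3/2}|J|^2$, for small $\delta$ the matrix $P$ lies strictly between $Y_c$ and $Y_{-c}$.
\end{proof}

From now on $\delta$ is fixed. To realize the splitting by a map we need to know that $\cV(P,J)$ and $\cW(P,J)$ are open in a suitable sense. They need not be open in $L$: for $a(v)=-v^{-3}$ the whole set $K_a$ lies in a quadric $N_\alpha$. Let $H_J\subset\R^3$ be the affine hull of $\Gamma(J)$, and let
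\[
N_J:=\{X\in L:\xi\in H_J\}.
\]

\begin{lemma}\label{openness}
For $P\in\cU_J$, the sets $\cV(P,J)$ and $\cW(P,J)$ are relatively open subsets of $N_J$, and $v\in J$ on both. Moreover, either $N_J=L$, or $N_J=N_\alpha$ for some $\alpha$ with $2\alpha_2\notin J$.
\end{lemma}

\begin{proof}
Consider the affine map $\rho\mapsto\int_J\Gamma\rho$ on $\{\rho\in C(J):\int_J\rho=1\}$. Its image is an affine subspace of $H_J$ whose closure contains $\Gamma(J)$, so the map is onto $H_J$ and hence open. The admissible densities form an open set, so $M_J$ is relatively open in $H_J$. The same holds for $J_\pm$.

By \eqref{mean}, both $\cV(P,J)$ and $\cW(P,J)$ are contained in $N_J\cap\{v\in J\}$. Let $Y=\lambda X_++(1-\lambda)X_-\in\cV(P,J)$, with $0<\lambda<1$, $X_\pm\in\cE_\pm(P,J)$ and $c$ as in \eqref{jump}. Here $[v]>0$ and $[\sigma]>0$. Let $Y'\in N_J$ be close to $Y$. The spaces $H_{J_-}$ and $H_{J_+}$ share a point, namely the value of $\Gamma$ at the midpoint of $J$. Therefore the direction space of $H_J$ is the sum of their direction spaces, and we can write
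\[
\xi(Y')=\lambda\xi'_++(1-\lambda)\xi'_-\qquad\text{with }\xi'_\pm\in H_{J_\pm}\text{ close to }\xi_\pm.
\]
In particular $\xi'_\pm\in M_{J_\pm}$. The first equation of \eqref{jump} for $\xi'_\pm$ has a root $c'$ close to $c$. The remaining equations in \eqref{jump} and \eqref{mean} prescribe the differences and the weighted means of $u'_\pm$ and of $j'_\pm$. They determine these four numbers, which are close to $u_\pm$ and $j_\pm$. We obtain rank-one connected matrices $X'_\pm\in\cE_\pm(P,J)$ with $Y'=\lambda X'_++(1-\lambda)X'_-$. Thus $\cV(P,J)$ is open in $N_J$. In the coordinates $(\xi,u,j)$ we have $N_J=H_J\times\R^2$, and translating segments in these coordinates shows that $\cW(P,J)$ is open as well.

Since $a$ is not affine on $J$, the space $H_J$ projects onto the $(v,\sigma)$-plane. So $H_J$ is either $\R^3$ or a plane $G=\alpha_0+\alpha_1v+\alpha_2\sigma$. In the second case $F+\frac12va=\alpha_0+\alpha_1v+\alpha_2a$ on $J$. As $a$ is Lipschitz on $J$, we can differentiate and get $3a+(v-2\alpha_2)a'=2\alpha_1$ almost everywhere. This means that $(v-2\alpha_2)^3(a-\frac23\alpha_1)$ is constant on $J$. If $2\alpha_2\in J$, the constant is zero and $a$ is constant on $J$, which contradicts \eqref{pinching}.
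\end{proof}

\subsection{The iteration}
We now repeat the splitting along the dyadic subintervals of $I$.

\begin{proposition}\label{main}
Let $I$ satisfy \eqref{pinching} and let $P\in\cU_I$. Then $P\notin K_a$, and statements (i) and (ii) of Theorem \ref{teo1} hold with
\[
K:=\big\{X_a(u,v):v\in I,\ |u-u(P)|\le2\sqrt m\,|I|\big\}.
\]
\end{proposition}

\begin{proof}
The strict Jensen inequality gives $\sigma(P)\ne a(v(P))$, so $P\notin K_a$.

Call \emph{chain} a sequence of pairs $(P_k,J_k)$ starting from $(P_0,J_0)=(P,I)$, in which $J_{k+1}$ is one of the halves $(J_k)_\pm$ and $P_{k+1}$ belongs to the corresponding set $\cE_\pm(P_k,J_k)$. Along a chain,
\[
|u(P_{k+1})-u(P_k)|<2^{-k}\sqrt m\,|I|,\qquad|j(P_k)|<4^{-k}m^{3/2}|I|^2,
\]
and both $\xi(P_k)$ and $\xi(P_{k+1})$ lie in the convex hull of $\Gamma(J_k)$. Since $\Gamma$ is Lipschitz on $I$, it follows from \eqref{Kcoord} that
\begin{equation}\label{chain}
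|P_{k+1}-P_k|+\dist(P_k,K)\le C2^{-k},
\end{equation}
where $C$ does not depend on $k$ or on the chain.

By Lemma \ref{splitting}, every $Y\in\cU_J$ is the barycenter of a laminate of finite order supported in $\cE(Y,J)$. Starting from the Dirac mass at $P$ and applying this $k$ times to all atoms, we get a laminate of finite order with barycenter $P$ whose atoms are $k$-th terms of chains. By \eqref{chain}, a subsequence converges weakly-$*$ to a laminate supported in $K$. This proves (i).

Let again $Y\in\cU_J$. By Lemma \ref{openness}, Proposition \ref{exhaustion} applies to the open set $\cW(Y,J)$ with target $\cV(Y,J)$, and to the open set $\cV(Y,J)$ with target $\cE(Y,J)$. Together with Lemma \ref{splitting}, this gives
\begin{equation}\label{generation}
Y\leadsto\cE(Y,J)\qquad\text{for every }Y\in\cU_J.
\end{equation}
Let $\Omega$ be bounded and open, and let $\psi_0(z):=Pz$. Suppose that $\Omega$ is covered up to a null set by countably many disjoint open sets, on each of which $D\psi_k$ is constant and equal to the $k$-th term of a chain. Applying \eqref{generation} on each of these sets and gluing, we obtain a Lipschitz map $\psi_{k+1}$ with the same property for $k+1$, and with $\psi_{k+1}(z)=Pz$ outside $\Omega$. By \eqref{chain}, the gradients $D\psi_k$ converge in $L^\infty$. The limit map $\psi$ equals $Pz$ outside $\Omega$ and satisfies $D\psi\in K$ a.e. in $\Omega$.

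For a general open set $\Omega$, apply this to the intersections of $\Omega$ with the open squares of a grid, and glue. The map $\psi(z)-Pz$ vanishes on the grid lines and has Lipschitz constant at most $\max_{X\in K}|X-P|$. If the grid is fine enough it is bounded by $\varepsilon$, which proves (ii).
\end{proof}

\section{Proof of Theorems \ref{teo1}, \ref{teo2} and \ref{teo3}}\label{SecProofs}

For a compact interval $I\subset I_0$ and $u\in\R$, let $P(I,u)\in L$ be the matrix with coordinates
\[
\xi=\frac1{|I|}\int_I\Gamma\,dv,\qquad u,\qquad j=0.
\]
Constant densities are admissible, so $P(I,u)\in\cU_I$ whenever $I$ satisfies \eqref{pinching}.

\begin{proof}[Proof of Theorem \ref{teo1}]
Choose $(u_0,v_0)\in O$ such that $a$ is differentiable at $v_0$. Since $a$ is strictly increasing and convex or concave, $a'(v_0)>0$, and the one-sided derivatives of $a$ at $v$ tend to $a'(v_0)$ as $v\to v_0$. Hence \eqref{pinching} holds with $m=a'(v_0)/\sqrt{1+\delta}$ on every sufficiently short interval $I$ centered at $v_0$. Apply Proposition \ref{main} to $P(I,u_0)$. If $I$ is short enough, then $K\subset X_a(O)$.
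\end{proof}

For the Riemann problems we replace the state behind a shock by a matrix $P(I,u)$. This is a one-dimensional version of the fan subsolutions of E. Chiodaroli, C. De Lellis and O. Kreml \cite{CDK}. Completing such a subsolution by a classical wave is an idea used in two dimensions by S. Markfelder and C. Klingenberg \cite{MK}. We first describe the part that is common to both proofs.

For a matrix field $M$ with columns $M^1,M^2$, let $\curl M:=\partial_tM^2-\partial_xM^1$. Let $X_L,P\in L$ both have $j=0$. We mark the coordinates of $X_L$ with the index $L$ and leave those of $P$ unmarked. Assume
\begin{equation}\label{shock}
v<v_L,\qquad\sigma<\sigma_L,\qquad u=u_L-\sqrt{(\sigma_L-\sigma)(v_L-v)},
\end{equation}
and set $c:=\sqrt{(\sigma_L-\sigma)/(v_L-v)}$. Let $M_R$ be a bounded field on $\{t>0,\,x>0\}$ whose first column equals $(\sigma,u,u\sigma)$, the first column of $P$, in some wedge $0<x<c't$. On $\{t>0\}$ define
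\[
M:=X_L\ \text{ for }x<-ct,\qquad M:=P\ \text{ in }W:=\{-ct<x<0\},\qquad M:=M_R\ \text{ for }x>0.
\]
The line $x=0$ does not contribute to $\curl M$. Across $x=-ct$ the first two equations of \eqref{jump} hold, so by \eqref{production}
\begin{equation}\label{curl}
\curl M=\big(0,\,0,\,c\,h(\xi_L,\xi)\big)\,\delta_0(x+ct)+(\curl M_R)|_{\{x>0\}},
\end{equation}
where $\delta_0$ is the Dirac mass. Suppose now that Proposition \ref{main} applies to $P$, and let $\psi$ be given by it for $\Omega=W$. The field
\[
\widetilde M:=M+D(\psi-Pz)
\]
has the same curl as $M$, equals $M$ a.e. outside $W$, and takes values in $K$ a.e. in $W$. As $\varepsilon\to0$ these fields converge weakly-$*$ to $M$, and none of them equals $M$. So there are infinitely many of them.

\begin{proof}[Proof of Theorem \ref{teo2}]
The substitution $(u,v,a)\mapsto(-u,-v,-a(-\,\cdot))$ changes the sign of $a''$, and $(x,u)\mapsto(-x,-u)$ exchanges the two wave families. Both preserve \eqref{psystem} and \eqref{entropy}. So we may assume that $a''<0$ and that the wave of negative speed is a shock. The middle state $(u_M,v_M)$ of the classical solution, which may coincide with $(u_R,v_R)$, then satisfies
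\[
v_M<v_L,\qquad u_M=u_L-\sqrt{(a(v_L)-a(v_M))(v_L-v_M)}.
\]
We use the standard description of the wave curves \cite[Chapter 17]{SM}: the left states $(u,v)$ that are joined to the right state $(u_R,v_R)$ by one admissible shock or rarefaction of positive speed, possibly trivial, form a curve $u=u_R+\Phi(-a(v))$, with $\Phi$ continuous and increasing.

For $v$ in a small compact neighborhood of $v_M$ and small $r>0$, the interval $[v-r,v+r]$ satisfies \eqref{pinching}. Let $a_r(v)$ be the mean of $a$ over this interval, let $a_0:=a$, and put
\[
d_r(v):=u_L-\sqrt{(a(v_L)-a_r(v))(v_L-v)}-u_R-\Phi(-a_r(v)).
\]
Near $v_M$ the functions $d_r$ are continuous and converge uniformly to $d_0$, which is strictly increasing and vanishes at $v_M$. Hence for small $r$ there are zeros $v_r$ of $d_r$ with $v_r\to v_M$. Set
\[
\sigma_r:=a_r(v_r),\qquad u_r:=u_R+\Phi(-\sigma_r),\qquad P:=P([v_r-r,v_r+r],u_r),\qquad X_L:=X_a(u_L,v_L).
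\]
Then \eqref{shock} holds. Let $M_R$ be the image under $X_a$ of the classical wave of positive speed that joins $(u_r,a^{-1}(\sigma_r))$ to $(u_R,v_R)$. Its first column near $x=0$ is that of $P$. As $r\to0$,
\[
h(\xi_L,\xi(P))\to\tfrac12\big(a(v_M)+a(v_L)\big)(v_L-v_M)-\int_{v_M}^{v_L}a\,dv,
\]
and this limit is negative by strict concavity. For small $r$, \eqref{curl} thus shows that the first two components of $\curl\widetilde M$ vanish and the third is non-positive. Since $\widetilde M\in K_a$ a.e., we have $\widetilde M=X_a(u,v)$ for a bounded solution $(u,v)$ of \eqref{psystem}--\eqref{entropy} with the given datum. Its values in $W$ are within $O(r)$ of $(u_r,v_r)$, which tends to $(u_M,v_M)$. The left state of the wave in $\{x>0\}$ has the same limit. This gives the last assertion of the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo3}]
Let $\beta:=1/(\gamma-1)$. To a state $(u,v,p)$ we associate the matrix in $L$ with the same $u$ and $v$ and with $\sigma=-p$, $e=\beta pv$, $j=0$. Then \eqref{euler} says that the associated field is curl-free. For $\kappa>0$, the states with $pv^\gamma=\kappa$ correspond exactly to the set $K_a$ with
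\[
I_0=(0,\infty),\qquad a(v)=-\kappa v^{-\gamma},\qquad F(v)=\beta\kappa v^{1-\gamma}.
\]
This $a$ is increasing and strictly concave. For small $r>0$, the interval $I=[(1-r)v,(1+r)v]$ satisfies \eqref{pinching} for all $\kappa$ and $v$. Let $\mu_s(r):=\frac1{2r}\int_{1-r}^{1+r}y^{-s}\,dy$. The matrix $P(I,u)$ has
\[
-\sigma=\kappa v^{-\gamma}\mu_\gamma(r),\qquad G=(\beta-\tfrac12)\kappa v^{1-\gamma}\mu_{\gamma-1}(r).
\]
Given any state $(u,v,p)$, we choose $\kappa:=pv^\gamma/\mu_\gamma(r)$ and call the resulting matrix $P_r(u,v,p)$. It satisfies
\[
\sigma=-p,\qquad e=\beta_rpv,\qquad\beta_r:=\tfrac12+(\beta-\tfrac12)\frac{\mu_{\gamma-1}(r)}{\mu_\gamma(r)},
\]
and $\beta_r\to\beta_0:=\beta$ as $r\to0$. If $X_L$ is the matrix of the left state, then the condition $h(\xi_L,\xi(P_r(u,v,p)))=0$ is equivalent to
\[
v=V_r(p):=v_L\,\frac{p+(2\beta+1)p_L}{(2\beta_r+1)p+p_L}.
\]

By reflection we may assume that the wave of negative speed in the classical solution is a shock. We use the following standard facts \cite[Chapter 18]{SM}. The pressure $p_M$ between the two acoustic waves satisfies $p_M>p_L$ and $p_MV_0(p_M)^\gamma>p_Lv_L^\gamma$. The left states that are joined to $U_R$ by one admissible wave of positive speed are parametrized by their pressure $p$, and they have velocity $u_R+\Phi(p)$ with $\Phi$ continuous and increasing. Finally, $p_M$ is a zero of $d_0$, where
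\[
d_r(p):=u_L-\sqrt{(p-p_L)(v_L-V_r(p))}-u_R-\Phi(p).
\]
Since $V_0$ is strictly decreasing and $V_0(p_L)=v_L$, the function $d_0$ is strictly decreasing near $p_M$. As before, for small $r$ there are zeros $p_r$ of $d_r$ with $p_r\to p_M$.

Let $P:=P_r(u_R+\Phi(p_r),V_r(p_r),p_r)$, and let $M_R$ be the field of the classical wave of positive speed with left pressure $p_r$ and right state $U_R$. Then \eqref{shock} holds and \eqref{curl} gives $\curl\widetilde M=0$. So $\widetilde M$ is the field of a bounded weak solution of \eqref{euler}, with $v$ and $p$ bounded away from zero. In $W$ this solution satisfies
\[
pv^\gamma=p_rV_r(p_r)^\gamma/\mu_\gamma(r)\quad\text{a.e.},
\]
and for small $r$ this constant is larger than $p_Lv_L^\gamma$. Hence $pv^\gamma$ is non-decreasing in $t$ for $x<0$. For $x>0$ the same holds because the classical wave is admissible. This proves \eqref{eulerentropy}.
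\end{proof}

\begin{remark}\label{sharp}
If the classical solution $(\bar u,\bar v)$ of \eqref{psystem} has no shock, it is the only bounded entropy solution with $v$ in a compact subset of $I_0$. This is the well-known relative entropy argument. Such a solution $(\bar u,\bar v)$ is locally Lipschitz for $t>0$, and
\begin{multline*}
\partial_t\Big(\tfrac12(u-\bar u)^2+F(v)-F(\bar v)-a(\bar v)(v-\bar v)\Big)-\partial_x\big((u-\bar u)(a(v)-a(\bar v))\big)\\
\le\partial_x\bar u\,\big(a(v)-a(\bar v)-a'(\bar v)(v-\bar v)\big).
\end{multline*}
The right-hand side is non-positive, because $\partial_x\bar u$ and $a''$ have opposite signs in a rarefaction. For the corresponding result on \eqref{euler}, see \cite{CF}.
\end{remark}

\section{Proof of Theorem \ref{teo4}}\label{SecGeneral}

For a general system there are no explicit formulas like those of Lemma \ref{segments}. We therefore determine all the splittings at once by a fixed point argument.

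\begin{proof}[Proof of Theorem \ref{teo4}]
An affine change of the variable $U$ acts on the matrices $X(U)$ by a translation and invertible row operations. So we may assume that $U_0=0$ and that $D^2\eta(0)$ is the identity. Differentiating $Dq=D\eta\,Df$ shows that $A:=Df(0)$ is symmetric. Let $\lambda_0\ne\lambda_1$ be simple eigenvalues with unit eigenvectors $r_0,r_1$, and extend $\lambda_k$ and $r_k$ to all $k\ge0$ with period two. As $U,U'\to0$ we have
\begin{equation}\label{taylor}
\begin{aligned}
f(U)-f(U')&=A(U-U')+o(|U-U'|),\\
\eta(U|U'):=\eta(U)-\eta(U')-D\eta(U')(U-U')&=\tfrac12|U-U'|^2+o(|U-U'|^2),\\
q(U|U'):=q(U)-q(U')-D\eta(U')(f(U)-f(U'))&=\tfrac12(U-U')\cdot A(U-U')+o(|U-U'|^2).
\end{aligned}
\end{equation}

Let $\varepsilon\in(0,\frac14)$ and $\rho>0$ be small, and put $\rho_k:=2^{-k}\rho$. To each word $w\in\{-1,1\}^k$, $k\ge0$, we attach an unknown
\[
\zeta_w=(b_w,y_w,s_w)\in\R\times r_k^\perp\times\R,\qquad|\zeta_w|\le\varepsilon.
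\]
Denoting by $w\pm$ the two extensions of $w$ by one letter, we set
\[
c_w:=\lambda_k+s_w,\qquad V_\emptyset:=r_0+y_\emptyset,\qquad V_{w\pm}:=\sqrt{1\pm b_w}\,(r_{k+1}+y_{w\pm}).
\]
Let $\omega_0,\omega_1,\dots$ be independent fair signs, let $w_k:=(\omega_0,\dots,\omega_{k-1})$, and define the random state
\[
U:=\sum_{k\ge0}\rho_k\,\omega_kV_{w_k}.
\]
For $w$ of length $k$, let $\EE_w$ be the expectation conditioned on $w_k=w$, and let $U_w:=\EE_wU$ and $P_w:=\EE_wX(U)$. We have $|U|\le4\rho$, and $|U-U_w|\le4\rho_k$ when $w_k=w$. Moreover,
\[
P_w=\tfrac12(P_{w+}+P_{w-}),\qquad\tfrac12(P_{w+}-P_{w-})=\EE_w[\omega_kX(U)].
\]
The first column of the last matrix is $c_w$ times the second if both
\[
R_w:=\rho_k^{-1}\,\EE_w\big[\omega_k(f(U)-c_wU)\big]\quad\text{and}\quad S_w:=\rho_k^{-2}\,\EE_w\big[\omega_k\big(q(U|U_w)-c_w\eta(U|U_w)\big)\big]
\]
vanish. We will choose the unknowns so that this happens for all $w$.

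Below, $o(1)$ refers to $\rho\to0$, and all error terms are uniform in $w$ and in the unknowns. By \eqref{taylor},
\[
R_w=(A-c_w)V_w+o(1)=(A-\lambda_k)y_w-s_wr_k+O(\varepsilon^2)+o(1).
\]
In $S_w$ we use \eqref{taylor} and expand the quadratic form. A mixed term with indices $k\le l<l'$ has mean zero, since $\omega_{l'}$ is independent of its other factors. The diagonal term $l=k$ has mean zero as well. Therefore
\[
S_w=\tfrac12\sum_{l>k}4^{k-l}\,\EE_w\big[\omega_k\,V_{w_l}\cdot(A-c_w)V_{w_l}\big]+o(1).
\]
Since $y_{w_l}\perp r_l$, we have $V_{w_l}\cdot(A-c_w)V_{w_l}=(1+\omega_{l-1}b_{w_{l-1}})(\lambda_l-c_w)+O(\varepsilon^2)$. After multiplication by $\omega_k$, the main term has mean zero unless $l=k+1$. Hence
\[
S_w=\tfrac18(\lambda_{k+1}-\lambda_k)b_w+O(\varepsilon^2)+o(1).
\]
We have shown that $(R_w,S_w)=\mathcal L_k\zeta_w+O(\varepsilon^2)+o(1)$, where
\[
\mathcal L_k(b,y,s):=\big((A-\lambda_k)y-sr_k,\ \tfrac18(\lambda_{k+1}-\lambda_k)b\big).
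\]
As $\lambda_k$ is simple, $\mathcal L_k$ is an isomorphism from $\R\times r_k^\perp\times\R$ onto $\R^n\times\R$. It depends only on the parity of $k$. If we choose first $\varepsilon$ and then $\rho$ small, the map
\[
(\zeta_w)_w\mapsto\big(\zeta_w-\mathcal L_k^{-1}(R_w,S_w)\big)_w
\]
sends the product of the balls $\{|\zeta_w|\le\varepsilon\}$ into itself. This product is convex and compact in the product topology. The map is continuous in that topology because the series defining $U$ converges uniformly. The Schauder--Tychonoff theorem gives a fixed point, at which all $R_w$ and $S_w$ vanish.

For this choice, the measures that give mass $2^{-k}$ to each $P_w$ with $w$ of length $k$ are laminates of finite order. They converge weakly-$*$ to the law of $X(U)$, which is therefore a laminate. It is not a Dirac mass, because $\EE[\omega_0U]=\rho V_\emptyset\ne0$.
\end{proof}

\section{$T_N$ configurations in $K_a$}\label{SecTN}

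As in \cite{JT}, distinct matrices $X_1,\dots,X_N$, $N\ge2$, form a \emph{$T_N$ configuration} if there are matrices $P_1,\dots,P_N$, $P_{N+1}=P_1$, and numbers $k_i>1$ such that
\[
\rank(P_{i+1}-P_i)\le1,\qquad X_i=P_i+k_i(P_{i+1}-P_i),\qquad i=1,\dots,N.
\]
For $a\in C^3$ with $a'>0$ and $a''\ne0$, the following statement is due to Krupa \cite{KR}. We include a short proof that needs no smoothness. It shows that every set $K_a$ in Theorem \ref{teo1} has a non-trivial rank-one convex hull without containing any $T_N$ configuration.

\begin{proposition}
If $a$ is as in Theorem \ref{teo1}, then $K_a$ contains no $T_N$ configuration, for any $N\ge2$.
\end{proposition}

\begin{proof}
By the symmetry used in the proof of Theorem \ref{teo2}, we may assume that $a$ is strictly convex. Suppose that the matrices $X_i=X_a(u_i,v_i)$ form a $T_N$ configuration. After a cyclic relabeling, $v_1=\max_iv_i$. A function $g$ that is affine along rank-one lines satisfies $g(P_{i+1})=(1-1/k_i)g(P_i)+g(X_i)/k_i$. Going once around the cycle, we find weights $t_i>0$ with sum one, independent of $g$, such that $g(P_1)=\sum_it_ig(X_i)$; compare \cite{SZ,JT}. We denote averages with these weights by $\langle\cdot\rangle$.

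The function $B(s):=a(v_1)-a(v_1-s)$ is increasing and strictly concave, and $B(0)=0$. Set
\[
r_i:=v_1-v_i\ge0,\qquad b_i:=B(r_i),\qquad w_i:=u_1-u_i,\qquad\phi_i:=\int_0^{r_i}B(s)\,ds.
\]
In $X_i-X_1$, subtract $u_1$ times the first row and $a(v_1)$ times the second row from the third, and then change the sign of the first two rows. The result is
\[
Z_i=\begin{bmatrix}b_i&w_i\\w_i&r_i\\w_ib_i&\frac12w_i^2+\phi_i\end{bmatrix}.
\]
Since $\rank(P_1-X_1)\le1$, the matrix $\langle Z\rangle$ has rank at most one. Taking for $g$ the upper minor of $X-X_1$, we also get $\langle w^2\rangle=\langle rb\rangle$. If all $r_i$ vanished, then so would all $w_i$, and the $X_i$ would coincide. Hence $\langle r\rangle$, $\langle b\rangle$ and $\langle rb\rangle$ are positive. The first column of $\langle Z\rangle$ is then $c$ times the second, with $c^2=\langle b\rangle/\langle r\rangle>0$. Strict concavity gives $\langle\phi\rangle>\frac12\langle rb\rangle$, so by the Cauchy--Schwarz inequality
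\[
c^2\langle rb\rangle^2<c^2\big\langle\tfrac12w^2+\phi\big\rangle^2=\langle wb\rangle^2\le\langle w^2\rangle\langle b^2\rangle=\langle rb\rangle\langle b^2\rangle.
\]
Thus $\langle b\rangle\langle rb\rangle<\langle r\rangle\langle b^2\rangle$. On the other hand, $B$ is increasing and $B(s)/s$ is decreasing, so
\[
\langle b\rangle\langle rb\rangle-\langle r\rangle\langle b^2\rangle=\tfrac12\sum_{i,l}t_it_l\,(b_i-b_l)(r_ib_l-r_lb_i)\ge0.
\]
This is a contradiction.
\end{proof}

\end{document}
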